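\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\SAut}{\mathrm{SAut}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Ell}{\mathrm{Ell}}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}
\title{Homomorphisms into $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the homomorphisms from a group with property (T) to $\Out(F_n)$ can all be put, on one subgroup of finite index, into triangular form with uniformly bounded diagonal blocks. Hence growth rates are uniformly bounded, and only finitely many characters occur on homology. The part off the diagonal cannot be bounded: for large $n$ the group $\Out(F_n)$ contains infinitely many pairwise non-conjugate copies of one Kazhdan group. So the finiteness and splitting theorems of Behrstock, Dru\c{t}u and Sapir for mapping class groups fail for $\Out(F_n)$. The positive result holds for all finitely generated free products.
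\end{abstract}

\maketitle

Behrstock, Dru\c{t}u and Sapir \cite{BDS,BDSa} proved that a group with property (T) has only finitely many conjugacy classes of homomorphisms into a given mapping class group. The purpose of this note is to find out what becomes of this when the target is $\Out(F_n)$. Below, $|\gamma|$ is the word length for a fixed finite generating set.

\begin{theorem}\label{main}
Let $\Gamma$ be a group with property {\rm(T)} and let $n\ge2$. There exist a finite index subgroup $\Gamma_0\le\Gamma$ and a constant $L$ with the following property. For every homomorphism $\rho\colon\Gamma\to\Out(F_n)$ there are a marked graph $X$ and subgraphs $X^0\subset X^1\subset\dots\subset X^k=X$, where $X^0$ is the vertex set, such that every $\rho(\gamma)$, $\gamma\in\Gamma_0$, is represented by a homotopy equivalence that preserves each $X^j$ and maps each edge of $X^j$ to an edge path with at most $L^{|\gamma|}$ edges outside $X^{j-1}$.
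\end{theorem}

In other words, the transition matrices are simultaneously block triangular, and the diagonal blocks are bounded independently of $\rho$. Up to conjugacy, the generators of $\Gamma_0$ act by one of finitely many formulas, in which only the paths inserted from lower strata are left unspecified. Nothing is assumed about $\rho$.

For $\phi\in\Out(F_n)$ let $\lambda(\phi)=\sup_g\limsup_k\|\phi^k(g)\|^{1/k}$ be the growth rate, where $\|\cdot\|$ is cyclically reduced length.

\begin{corollary}\label{growth}
Let $\Gamma$ have property {\rm(T)} and let $n\ge 2$.
\begin{enumerate}
\item There is $L$ such that $\lambda(\rho(\gamma))\le L^{|\gamma|}$ for all $\gamma\in\Gamma$ and all homomorphisms $\rho\colon\Gamma\to\Out(F_n)$.
\item The representations of $\Gamma$ on $H_1(F_n)$ induced by these homomorphisms have only finitely many distinct characters.
\end{enumerate}
\end{corollary}

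The inserted paths in Theorem \ref{main} cannot be bounded.

\begin{theorem}\label{example}
There is a group $\Lambda$ with property {\rm(T)} such that, for all sufficiently large $n$, the group $\Out(F_n)$ contains infinitely many pairwise non-conjugate subgroups isomorphic to $\Lambda$.
\end{theorem}

By \cite{Sh}, $\Lambda$ is a quotient of a finitely presented group with property (T), and no finite index subgroup of such a group splits. Hence the virtual splitting theorem \cite[Theorem 1]{BDSa} also fails for $\Out(F_n)$.

The finiteness theorem is presented in \cite{BDSa} as a rank one phenomenon, and is contrasted there with Kassabov's example of the evaluation maps $SL_3(\Z[x])\to SL_3(\Z)$. Our results put $\Out(F_n)$ strictly between mapping class groups and lattices of higher rank. It has unipotent families of homomorphisms, similar to the self-embeddings of $\Z^3\rtimes SL_3(\Z)$ that rescale $\Z^3$. It has no families like Kassabov's, in which the eigenvalues vary.

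The closest earlier results that we know are the following. The method of degenerating actions is due to Bestvina and Paulin \cite{Bes,Pau2}. Zeidler \cite{Ze} extended the finiteness theorem of \cite{BDS} to groups with an invariant coarse median of finite rank. This does not cover $\Out(F_n)$, $n\ge3$, whose Dehn function is exponential, whereas that of a coarse median group is at most quadratic \cite{Bow}. Bridson and Wade \cite{BW} showed that irreducible higher rank lattices have finite image in $\Out(F_n)$. This is false for general Kazhdan groups, since $\Aut(F_n)$ has property (T) for $n\ge6$ by Kaluba, Kielak and Nowak \cite{KKN}. Their estimate of the Kazhdan constants is used for Theorem \ref{example}.

As in \cite{BDS}, we pass to an ultralimit and apply property (T) to a system of walls. Free factors play the part of subsurfaces, as they do in \cite{BF}. We use no distance formula and no median. In their place we use a descending chain condition for free factors (Lemma \ref{closed}) and a Helly theorem for Outer space (Theorem \ref{helly}). The latter does the work that the realization theorem of \cite{BKMM} does for surfaces.

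\medskip

The proof of Theorem \ref{main} is an induction, for which we need relative versions of all the objects. Let $G=A_1*\dots*A_p*F_r$ be a finitely generated group, with all $A_j$ non-trivial, and let $\cA$ be the set of conjugacy classes of the $A_j$. Put $\xi=\xi(G,\cA)=p+2r$. We always assume that $\xi\ge2$. A subgroup is \emph{peripheral} if it is trivial or conjugate into some $A_j$. We write $\Out(G,\cA)$ for the subgroup of $\Out(G)$ fixing each member of $\cA$.

A \emph{free splitting} is a minimal simplicial $G$-tree, not a point, with trivial edge stabilizers, in which every $A_j$ is elliptic. Free splittings are taken up to equivariant homeomorphism. Their vertices are the branch points and the points with non-trivial stabilizer; for $G=\Z$ we use the line with one orbit of vertices. A \emph{Grushko tree} is a free splitting whose vertex stabilizers are peripheral. It has at most $d=2\xi$ orbits of edges. A \emph{factor} is a non-peripheral vertex stabilizer of some free splitting. We use the following standard consequences of Bass--Serre theory.

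\begin{itemize}
\item[(F1)] A factor $C$ is its own normalizer. It is the free product of conjugates of $p'$ distinct groups $A_j$ and a free group $F_{r'}$. This defines a pair $(C,\cA_C)$, and we put $\xi(C)=p'+2r'$. The group $G$ is the free product of $C$, conjugates of the remaining $A_j$, and $F_{r-r'}$. We have $2\le\xi(C)<\xi$, and $\xi(C)<\xi(D)$ if $C$ is properly contained in a factor $D$.
\item[(F2)] A free splitting has at most $\xi$ orbits of vertices with non-trivial stabilizer, and it is a collapse of a Grushko tree.
\item[(F3)] If $C,D$ are factors, then the non-peripheral groups among the $C\cap gDg^{-1}$, $g\in G$, are factors, and they form at most $\xi$ conjugacy classes. (Let $C$ act on a free splitting in which $D$ is a vertex stabilizer.)
\end{itemize}

\begin{defn}
A \emph{filtration} of a Grushko tree $T$ is a chain of $G$-invariant subgraphs $T^0\subset\dots\subset T^k=T$, where $T^0$ is the vertex set $V(T)$. An element of $\Out(G,\cA)$ represented by an automorphism $\alpha$ is \emph{$L$-triangular} if there is a map $f\colon V(T)\to V(T)$ with $f(gv)=\alpha(g)f(v)$ such that, for every $j$ and every edge $vw$ of $T^j$, the segment $[f(v),f(w)]$ lies in $T^j$ and has at most $L$ edges outside $T^{j-1}$. When $k=1$ we say that the element is \emph{$L$-Lipschitz} on $T$.
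\end{defn}

The choice of $\alpha$ does not matter, because $f$ may be composed with an element of $G$. The product of an $L$-triangular and an $L'$-triangular element is $LL'$-triangular.

We need only two consequences of property (T). A group has \emph{property $F\R$} if each of its isometric actions on an $\R$-tree has a fixed point; this follows from (T) by \cite{HV}. A group $\Gamma$ has \emph{property $FW$} if, whenever it acts on a set $\Omega$ and $E\subset\Omega$ satisfies $|E\triangle\gamma E|<\infty$ for all $\gamma$, some invariant subset has finite symmetric difference with $E$. If $\Gamma$ has (T), then $1_E-v$ is invariant for some real $v\in\ell^2(\Omega)$, and $\{1_E-v>1/2\}$ is such a subset. For finitely generated groups, $FW$ is the fixed point property for CAT(0) cube complexes; see \cite{Cor}. Kazhdan groups are finitely generated and (T) passes to subgroups of finite index. So Theorem \ref{main} is the case $p=0$ of the next statement, with $X=T/F_n$.

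\begin{theorem}\label{general}
Let $\Gamma$ be a finitely generated group all of whose finite index subgroups have properties $F\R$ and $FW$. For every pair $(G,\cA)$ there exist a finite index subgroup $\Gamma_0\le\Gamma$ and a constant $L$ such that every homomorphism $\rho\colon\Gamma\to\Out(G,\cA)$ admits a filtered Grushko tree $T$ on which $\rho(\gamma)$ is $L^{|\gamma|}$-triangular for all $\gamma\in\Gamma_0$.
\end{theorem}

If $\xi=2$, there is only one free splitting, and every element of $\Out(G,\cA)$ is $1$-Lipschitz on it. So we assume that $\xi\ge3$ until the proof of Theorem \ref{general}.

Let $\FS$ be the graph whose vertices are the free splittings, two of them being adjacent if one is a collapse of the other.

\begin{theorem}[Handel--Mosher \cite{HM} for $p=0$; Horbez {\cite[Theorem 2.1]{Hor}} in general]\label{hyp}
The graph $\FS$ is connected and Gromov hyperbolic.
\end{theorem}

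Let $C$ be a factor or $G$ itself. Denote by $\FS_C$ the full subgraph of $\FS$ on the splittings in which $C$ is not elliptic, and by $\dist_C$ its path metric, with the value $\infty$ allowed. Then $\FS_G=\FS$, and every Grushko tree belongs to every $\FS_C$.

Call a Grushko tree \emph{reduced} if either $p\ge1$ and all vertex stabilizers are non-trivial, or $p=0$ and there is one orbit of vertices. Every Grushko tree collapses onto a reduced one. Given a reduced tree $T$, we define an equivariant map $\pi_S\colon V(T)\to V(S)$ for every free splitting $S$.

If $p\ge1$, let $\pi_S(v)$ be the unique vertex fixed by the stabilizer of $v$. If $p=0$, identify $T$ with the Cayley tree of a basis $a,b,\dots$ of $G$. For $o\in S$, the median of $a^No$, $a^{-N}o$, $b^No$ is, for all large $N$, a vertex $m_S$ independent of $N$ and $o$. Indeed, if $a$ is elliptic it is the fixed point of $a$. Otherwise it is the projection to the axis of $a$ of the fixed point, or of the attracting end, of $b$. Put $\pi_S(g)=gm_S$.

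In both cases $\pi_S$ is injective when $S$ is a Grushko tree. Since collapses preserve medians, we also have
\begin{equation}\label{natural}
\pi_T=\mathrm{id},\qquad c\circ\pi_S=\pi_{S'}\ \text{ for every collapse } c\colon S\to S'.
\end{equation}

Let $\cO$ be the unprojectivized Outer space, that is, the set of Grushko trees with invariant positive edge lengths. Translation lengths embed $\cO$ in $\R^G$, and the induced metrizable topology is the equivariant Gromov--Hausdorff topology \cite{Pau1}. The space $\cO$ is a countable union of open cones, hence of closed cubes, of dimension at most $d$. By the countable sum theorem its covering dimension is at most $d$.

The contraction in the next lemma is Skora's. The distance estimate adapts the combing argument of \cite{HM}; compare also Hatcher's flow on sphere systems \cite{Hat}. What matters for us is that one contraction works for all $C$.

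\begin{lemma}\label{contract}
Let $T$ be a reduced Grushko tree. There is a homotopy $h\colon\cO\times[0,1]\to\cO$ from the identity to a constant map such that
$$\dist_C(h(S,t),T)\le\dist_C(S,T)$$
for all $S$ and $t$, whenever $C$ is a factor or $C=G$.
\end{lemma}

\begin{proof}
\emph{Step 1.}\quad Say that a simplicial $G$-tree $U$ lies \emph{between} $T$ and a free splitting $S$ if, after equivariantly subdividing $U$ and $S$, there are equivariant maps $\eta\colon V(T)\to V(U)$ and $\psi\colon U\to S$ with the following properties:
\begin{itemize}
\item $\psi$ maps edges onto edges, and $\psi\eta=\pi_S$;
\item the segments $[\eta(v),\eta(w)]$, where $vw$ is an edge of $T$, cover $U$, and $\psi$ is injective on each of them.
\end{itemize}
The existence of $\eta$ and $\psi$ implies that the minimal subtree $U_{\min}$ is a free splitting, and that it belongs to $\FS_C$ if $S$ does. We prove that
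\begin{equation}\label{between}
\dist_C(U_{\min},T)\le\dist_C(S,T)
\end{equation}
by induction on the right hand side, which we may assume finite.

If $S=T$, then $\psi$ maps each $[\eta(v),\eta(w)]$ homeomorphically onto the edge $vw$. The inverses fit together to a surjective section of $\psi$, so $U=T$. Otherwise let $S'$ be a neighbor of $S$ in $\FS_C$ that is closer to $T$. It suffices to find $U'$ between $T$ and $S'$ such that one of $U,U'$ is a collapse of the other. Such a collapse restricts to a collapse of the minimal subtrees, which are therefore equal or adjacent.

Suppose that $c\colon S\to S'$ is a collapse. Obtain $U'$ from $U$ by collapsing the edges that $c\psi$ maps to points. The map $\psi$ identifies $[\eta(v),\eta(w)]$ with $[\pi_S(v),\pi_S(w)]$, and corresponding edges are collapsed in these two segments. Together with \eqref{natural}, this shows that $U'$ lies between $T$ and $S'$.

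Suppose that $c\colon S'\to S$ is a collapse. The fiber product $\widehat U=\{(u,s)\in U\times S':\psi(u)=c(s)\}$ is obtained from $U$ by replacing each vertex $u$ with the tree $c^{-1}(\psi(u))$, so it is a tree. Its projection $\psi'$ to $S'$ maps edges onto edges. By \eqref{natural}, $\eta'(v)=(\eta(v),\pi_{S'}(v))$ is a vertex of $\widehat U$. The preimage of $[\eta(v),\eta(w)]$ in $\widehat U$ is a subtree containing $\eta'(v)$ and $\eta'(w)$, and $\psi'$ is injective on it. Let $U'$ be the union of the segments $[\eta'(v),\eta'(w)]$ over the edges $vw$ of $T$. This subtree lies between $T$ and $S'$, and it collapses onto $U$. This proves \eqref{between}.

\medskip
\emph{Step 2.}\quad For $S\in\cO$ let $T(S)$ be the tree $T$ in which each edge $vw$ is given the length of $[\pi_S(v),\pi_S(w)]$. Then $\pi_S$ extends to a morphism $f_S\colon T(S)\to S$ that is isometric on edges.

The distance between $\pi_S(v)$ and $\pi_S(w)$ is a continuous function of $S$, for any two vertices $v,w$. For $p\ge1$ it is half the translation length of $gg'$, where $g,g'\ne1$ fix $v,w$ respectively. For $p=0$, the axes of $a$ and $b$ overlap in length less than the sum of their translation lengths. So in the definition of $m_S$ a single $N$ serves for all pointed trees $(S,o)$ near a given one. Continuity follows, since the distance between two medians is a continuous function of the distances between the six points involved. Hence $f_S$ depends continuously on $S$ in the equivariant Gromov--Hausdorff topology.

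Guirardel and Levitt \cite[Section 3, Propositions 3.4 and 3.6]{GL} factor every morphism $f\colon U_0\to U_\infty$ of cocompact metric simplicial $G$-trees as a composition of surjective morphisms $U_0\to U_t\to U_\infty$, $t\in[0,\infty]$, where $U_t$ is simplicial and depends continuously on $(f,t)$. For $f=f_S$ the tree $U_t$ lies between $T$ and $S$. Its minimal subtree belongs to $\cO$ and has the same translation lengths. Letting $t$ decrease from $\infty$ to $0$, we get a homotopy from the identity of $\cO$ to the map $S\mapsto T(S)$. We then change all edge lengths of $T(S)$ linearly to $1$. The required inequality is \eqref{between}.
\end{proof}

\begin{theorem}\label{helly}
For any Grushko trees $T_0,\dots,T_{d+1}$ there is a Grushko tree $U$ with the following property. Let $C$ be a factor or $G$. If some $d+1$ of the trees $T_j$ form a set of $\dist_C$-diameter at most $R$, then $U$ is within $\dist_C$-distance $(d+1)(R+3)$ of each of these $d+1$ trees.
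\end{theorem}

\begin{proof}
Collapsing $T_j$ to a reduced tree moves it by at most $1$ in every $\dist_C$. So it suffices to prove the bound $(d+1)R$ for reduced trees.

Let $\Delta$ be the simplex with vertex set $\{0,\dots,d+1\}$. For a set $J$ of vertices let $\Delta_J$ be the face spanned by $J$, and let $R_C(J)$ be the $\dist_C$-diameter of $\{T_j:j\in J\}$. We construct a continuous map $\Phi\colon\Delta\to\cO$ such that, for all $J$ and $C$, each tree in $\Phi(\Delta_J)$ is within $\dist_C$-distance $(|J|-1)R_C(J)$ of some $T_j$ with $j\in J$.

Send the vertex $j$ to $T_j$ with any metric. Suppose that $|J|\ge2$ and that $\Phi$ is defined on $\partial\Delta_J$, and choose $j\in J$. By induction and the triangle inequality, $\Phi(\partial\Delta_J)$ lies within $(|J|-1)R_C(J)$ of $T_j$, for every $C$. View $\Delta_J$ as the cone on its boundary, and extend $\Phi$ by the contraction of Lemma \ref{contract} for $T_j$. The same bound then holds on $\Delta_J$.

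Karasev's central point theorem \cite[Theorem 1.1 with $r=2$]{Kar} says that, for a continuous map from a $(d+1)$-simplex to a metric space of covering dimension at most $d$, the images of all the $d$-dimensional faces have a common point. Take $U$ to be such a point for $\Phi$.
\end{proof}

Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. All statements about sequences are meant $\omega$-almost surely. Let $\cF$ be the ultrapower of the set of conjugacy classes of factors. For $\bC=(C_i)$ and $\bD=(D_i)$ in $\cF$ put $\xi(\bC)=\lim_\omega\xi(C_i)$, and write $\bC\le\bD$ if $C_i$ is conjugate into $D_i$. By (F1), $\bC<\bD$ implies $\xi(\bC)<\xi(\bD)$. Call a subset of $\cF$ \emph{closed} if it is a finite, possibly empty, union of sets of the form $\{\bC:\bC\le\bD\}$.

Let $\bT=(T_i)$ and $\bT'=(T'_i)$ be sequences of Grushko trees for which $\dist_G(T_i,T_i')$ is bounded. Put
$$\delta(\bT,\bT')=\{\bC\in\cF:\ \lim\nolimits_\omega\dist_{C_i}(T_i,T'_i)=\infty\}.$$
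A \emph{chain} from $\bT$ to $\bT'$ is a sequence $P=(P_i)$ of paths of bounded length in $\FS$, where $P_i$ joins $T_i$ to $T_i'$. Let $\Ell(P)$ be the set of $\bC\in\cF$ such that $C_i$ is elliptic in some splitting on $P_i$. This set is closed by (F2).

\begin{lemma}\label{closed}
There are finitely many chains $P^1,\dots,P^m$ from $\bT$ to $\bT'$, with $m\ge1$, such that $\delta(\bT,\bT')=\bigcap_l\Ell(P^l)$. This set is closed.
\end{lemma}

\begin{proof}
By definition, $\delta(\bT,\bT')$ is the intersection of the sets $\Ell(P)$ over all chains. By (F3), the intersection of two closed sets is closed. So it suffices to prove the descending chain condition for closed sets.

For a closed set $Z$ let $n_k(Z)$ be the number of its maximal elements $\bC$ with $\xi(\bC)=k$. Let $Z\subsetneq Z'$ be closed, and let $k$ be the largest value of $\xi$ on $Z'\setminus Z$. The elements of $Z'\setminus Z$ with $\xi=k$ are maximal in $Z'$, and so are the maximal elements of $Z$ with $\xi\ge k$. Hence $n_j(Z)=n_j(Z')$ for $j>k$, and $n_k(Z)<n_k(Z')$. Thus the vector $(n_{\xi-1},\dots,n_2)$ decreases lexicographically.
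\end{proof}

We next show that $\bT$ and $\bT'$ are close when $\delta(\bT,\bT')$ is empty. From now on all edges have length $1$. In the next two lemmas the trees $T_i'$ are reduced, and $\pi_S$ denotes the map $V(T_i')\to V(S)$ defined above. A \emph{long segment} is a sequence $\sigma=(\sigma_i)$ of simplicial segments $\sigma_i\subset T_i$ whose lengths have $\omega$-limit $\infty$. Given subgroups $D_i\le G$, we say that $\sigma$ is \emph{$(D_i)$-finite} if the edges of $\sigma_i$ lie in a bounded number of $D_i$-orbits.

\begin{lemma}\label{segments}
Let $P$ be a chain from $\bT$ to $\bT'$. Let $\sigma$ be a long segment with $\sigma_i\subset[\pi_{T_i}(v_i),\pi_{T_i}(w_i)]$ for some edges $v_iw_i$ of $T_i'$. Then $\sigma$ contains a long segment that is $(D_i)$-finite, where $D_i$ is a vertex stabilizer of a splitting on $P_i$.
\end{lemma}

\begin{proof}
We omit the index $i$. Let $P$ be the path $T=S_0,\dots,S_N=T'$, where we may assume that $N$ does not depend on $i$. For $1\le j\le N$ choose a Grushko tree $R_j$ that collapses onto both $S_{j-1}$ and $S_j$. Put $R_0=T$ and $R_{N+1}=T'$. Then both $R_j$ and $R_{j+1}$ collapse onto $S_j$, for $0\le j\le N$.

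Choose equivariant maps $h_j\colon V(R_{j+1})\to V(R_j)$ that commute with the collapses onto $S_j$ and satisfy $h_j\pi_{R_{j+1}}=\pi_{R_j}$. This is possible by \eqref{natural}, since $\pi_{R_{j+1}}$ is injective and the vertices outside its image have trivial stabilizers. Put $H_j=h_0\cdots h_{j-1}\colon V(R_j)\to V(T)$. Then $H_0=\mathrm{id}$ and $H_{N+1}=\pi_T$. Call $[H_j(v),H_j(w)]$ a \emph{$j$-segment} if $vw$ is an edge of $R_j$. We prove the conclusion, by induction on $j$, for every long segment contained in a $j$-segment. For $j=0$ there is no such long segment.

Let $\sigma$ lie in the $(j+1)$-segment of an edge $vw$. This edge maps to an edge or a vertex of $S_j$. So $[h_j(v),h_j(w)]$ consists of at most one edge and at most two segments that lie in fibers of the collapse $R_j\to S_j$ over vertices. For such a fiber $Z$, let $W(Z)$ be the union of the $j$-segments of the edges of $Z$; it is a subtree of $T$. Then $\sigma$ is covered by one $j$-segment and two trees $W(Z)$. Passing to a long subsegment and using the inductive hypothesis, we may assume that $\sigma\subset W=W(Z)$.

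The stabilizer $D$ of $Z$ is a vertex stabilizer of $S_j$. It preserves $W$, and it has at most $d$ orbits of edges in $Z$. Mark the points of $H_j(V(Z))$, the branch points of $W$, and the points of $W$ with non-trivial stabilizer in $D$. The marked points cut $W$ into \emph{arcs}. Every arc lies in a single $j$-segment, because $W$ is covered by $j$-segments with marked endpoints and does not branch inside an arc.

The number of $D$-orbits of arcs is bounded in terms of $\xi$. Indeed, $W/D$ is a finite graph of groups with trivial edge groups, peripheral vertex groups and fundamental group $D$. By (F1), its first Betti number and the number of its non-trivial vertex groups are at most $\xi$. Each leaf with trivial group comes from $H_j(V(Z))$. So the number of leaves is bounded, and hence so is the number of branch points.

If $\sigma$ meets an arc in a long segment, we apply the inductive hypothesis. Otherwise $\sigma$ consists of two bounded end pieces and of whole arcs of bounded length. Its edges then lie in a bounded number of $D$-orbits.
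\end{proof}

\begin{lemma}\label{bounded}
If $\delta(\bT,\bT')=\emptyset$, then the maps $\pi_{T_i}\colon V(T'_i)\to V(T_i)$ have bounded Lipschitz constants.
\end{lemma}

\begin{proof}
Suppose not. Then the images of suitable edges of the $T_i'$ form a long segment. Take $P^1,\dots,P^m$ from Lemma \ref{closed}, and apply Lemma \ref{segments} to each of them in turn. We get a long segment $\sigma$ that is $(D^l_i)$-finite for every $l$, where $D_i^l$ is a vertex stabilizer of a splitting on $P_i^l$.

Orient $\sigma_i$. By the pigeonhole principle it has two distinct oriented edges $e,e'$ that lie in the same $D_i^l$-orbit for every $l$. Edge stabilizers are trivial, so only one $g\in G$ takes $e$ to $e'$. It therefore belongs to $C_i=\bigcap_lD_i^l$. Since $e$ and $e'$ are coherently oriented, $g$ is hyperbolic in $T_i$. So $C_i$ and all the $D_i^l$ are non-peripheral, and $C_i$ is a factor by (F3). But then $(C_i)\in\bigcap_l\Ell(P^l)=\emptyset$, a contradiction.
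\end{proof}

The following dichotomy produces the diagonal blocks.

\begin{theorem}\label{dichotomy}
Let $\Gamma$ be a group with properties $F\R$ and $FW$, generated by a finite symmetric set $\Sigma$. There is $L$ such that for every homomorphism $\rho\colon\Gamma\to\Out(G,\cA)$ at least one of the following holds:
\begin{enumerate}
\item the conjugacy class of some factor has a $\rho(\Gamma)$-orbit of size at most $L$;
\item there is a Grushko tree on which every $\rho(s)$, $s\in\Sigma$, is $L$-Lipschitz.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose not, and let $\rho_i$ violate both conditions for $L=i$. The sequence $(\rho_i)$ defines an action of $\Gamma$ on $\cF$. All its orbits are infinite. Indeed, a finite index subgroup fixing $(C_i)$ is finitely generated, so it would fix the class of $C_i$ for $\omega$-almost all $i$.

\medskip
\emph{Step 1.}\quad Let $\mu_i=\min_{S}\max_{s\in\Sigma}\dist_G(S,\rho_i(s)S)$, and let $S_i$ realize the minimum. Suppose that $\lim_\omega\mu_i=\infty$. By Theorem \ref{hyp}, the ultralimit of the pointed spaces $(\FS,\dist_G/\mu_i,S_i)$ is an $\R$-tree. The group $\Gamma$ acts on it, and every point is moved at least $1$ by some generator. This contradicts $F\R$, so $\mu_i$ is bounded.

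Let $Y$ be the set of sequences of Grushko trees at bounded $\dist_G$-distance from $(S_i)$. It is non-empty by (F2), and $\Gamma$ acts on it. For $\bC\in\cF$ the condition $\bC\notin\delta(\bT,\bT')$ is an equivalence relation on $Y$. We call its classes \emph{$\bC$-classes}. An element $\gamma$ takes $\bC$-classes to $\gamma\bC$-classes.

\medskip
\emph{Step 2.}\quad Say that $\bT\in Y$ has \emph{level at most $k$} if $\xi(\bC)\le k$ for all $\gamma\in\Gamma$ and all $\bC\in\delta(\bT,\gamma\bT)$. Every point has level at most $\xi-1$. Given $\bT$ of level at most $k$, we find $\bU\in Y$ of level at most $k-1$.

Let $\cF_k=\{\bC\in\cF:\xi(\bC)=k\}$. The elements of $\cF_k\cap\delta(\bT,\gamma\bT)$ are maximal in $\delta(\bT,\gamma\bT)$, so by Lemma \ref{closed} there are finitely many of them for each $\gamma$. Let $\Omega$ be the set of pairs $(\bC,y)$, where $\bC\in\cF_k$ and $y$ is a $\bC$-class. Let $E\subset\Omega$ consist of the pairs with $\bT\in y$. We have just seen that $E\triangle\gamma E$ is finite for every $\gamma$. By $FW$ there is an invariant set $E'$ with $E\triangle E'$ finite.

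The number of elements of $E'$ lying over $\bC$ is constant along $\Gamma$-orbits, and it equals $1$ for all but finitely many $\bC\in\cF_k$. As the orbits are infinite, it always equals $1$. We have thus chosen a $\bC$-class $y_\bC$ for each $\bC\in\cF_k$ in such a way that $\gamma y_\bC=y_{\gamma\bC}$ and the set
$$B=\{\bC\in\cF_k:\bT\notin y_\bC\}$$
is finite. Note that $\gamma\bT\notin y_\bC$ exactly when $\bC\in\gamma B$.

In an action without finite orbits, any finite set can be moved off any other finite set \cite{Neu}. So there are $\gamma_0,\dots,\gamma_{d+1}\in\Gamma$ for which the sets $\gamma_jB$ are pairwise disjoint. Apply Theorem \ref{helly}, term by term, to $\gamma_0\bT,\dots,\gamma_{d+1}\bT$, and call the resulting sequence $\bU$. The case $C=G$ shows that $\bU\in Y$.

If $\xi(\bC)=k$, then at least $d+1$ of the points $\gamma_j\bT$ lie in $y_\bC$, so $\bU\in y_\bC$. If $\xi(\bC)>k$, then the whole orbit of $\bT$ lies in one $\bC$-class, which we also denote by $y_\bC$, and again $\bU\in y_\bC$. The family $(y_\bC)$ is equivariant. Hence $\gamma\bU\in y_\bC$ for all $\gamma$ and all $\bC$ with $\xi(\bC)\ge k$. So $\bU$ has level at most $k-1$.

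\medskip
\emph{Step 3.}\quad Repeating Step 2, we reach a point $\bU=(U_i)$ of level at most $1$. By (F1) this means that $\delta(\bU,\gamma\bU)=\emptyset$ for all $\gamma$. We may assume that the $U_i$ are reduced, since collapsing them changes no $\bC$-class. Let $s\in\Sigma$, and let $\alpha_i$ represent $\rho_i(s)$. The tree $\rho_i(s)^{-1}U_i$ is $U_i$ with the action precomposed by $\alpha_i$. So Lemma \ref{bounded} gives maps $f_i\colon V(U_i)\to V(U_i)$ with $f_i(gv)=\alpha_i(g)f_i(v)$ and with bounded Lipschitz constants. As $\Sigma$ is finite, this contradicts the choice of the $\rho_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
We use induction on $\xi$, for all $\Gamma$ and $(G,\cA)$ at once. The case $\xi=2$ was noted above. Let $L_1$ be given by Theorem \ref{dichotomy}. Let $\Gamma_1$ be the intersection of all subgroups of index at most $L_1$ in $\Gamma$; it has finite index. If $\rho$ satisfies (2), we use the filtration with one step. So suppose that $\rho(\Gamma_1)$ fixes the conjugacy class of a factor $C$.

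Let $\cA'$ consist of the class of $C$ and the classes of those $A_j$ that are not conjugate into $C$. Then $\rho(\Gamma_1)\le\Out(G,\cA')$. Since $C$ is its own normalizer, restriction also gives a homomorphism $\Gamma_1\to\Out(C,\cA_C)$. Both $\xi(C)$ and $\xi(G,\cA')=\xi-\xi(C)+1$ lie between $2$ and $\xi-1$. By (F1), as $\rho$ varies, the pairs $(C,\cA_C)$ and $(G,\cA')$ fall into finitely many isomorphism types. Apply the inductive hypothesis to $\Gamma_1$ and each of these types, and recall that $\Gamma_1$ is undistorted in $\Gamma$. We obtain a finite index subgroup $\Gamma_0\le\Gamma_1$ and a constant $L\ge L_1$, both independent of $\rho$. We also obtain filtered Grushko trees $R$ for $(C,\cA_C)$ and $S$ for $(G,\cA')$, on which every $\gamma\in\Gamma_0$ is $L^{|\gamma|}$-triangular.

In $S$, replace the vertex fixed by $C$ with $R$, attach the incident edges to vertices of $R$, and do so equivariantly. The result is a Grushko tree $T$ for $(G,\cA)$, with a collapse $c\colon T\to S$. If the filtration of $R$ has $k$ steps, put
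$$T^j=V(T)\cup GR^j\quad(j\le k),\qquad T^{k+j}=c^{-1}(S^j).$$
Given $\gamma\in\Gamma_0$, represent $\rho(\gamma)$ by an automorphism $\alpha$ with $\alpha(C)=C$, and let $f_R$, $f_S$ be the corresponding maps on vertices. Define $f(gv)=\alpha(g)f_R(v)$ for $v\in V(R)$. On the other vertices choose $f$ to be $\alpha$-equivariant with $cf=f_Sc$; a choice is needed only at vertices with trivial stabilizer. The required condition holds for the edges of $GR$ because it holds for $f_R$. It holds for any other edge $vw$ because $c$ maps $[f(v),f(w)]$ onto $[f_Sc(v),f_Sc(w)]$ and collapses only edges of $T^k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{growth}]
For $\gamma\in\Gamma_0$, the transition matrix of the map in Theorem \ref{main} is block triangular, and its diagonal blocks have column sums at most $L^{|\gamma|}$. So its spectral radius, which is an upper bound for $\lambda(\rho(\gamma))$, is at most $L^{|\gamma|}$. An arbitrary $\gamma$ has a power $\gamma^e\in\Gamma_0$ with $e\ge1$, and $\lambda(\rho(\gamma))^e=\lambda(\rho(\gamma^e))\le L^{e|\gamma|}$. This proves (1).

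The eigenvalues of $\rho(\gamma)$ on $H_1(F_n)$ have modulus at most $\lambda(\rho(\gamma))$. So its trace is an integer of modulus at most $nL^{|\gamma|}$. Apply the Hilbert basis theorem to the functions $\mathrm{tr}\,\tau(\gamma)-\mathrm{tr}\,\tau'(\gamma)$ on the variety of pairs $(\tau,\tau')$ of $n$-dimensional representations. It shows that a character of degree $n$ is determined by its values on a fixed finite subset of $\Gamma$. This proves (2).
\end{proof}

This argument applies to every group as in Theorem \ref{general}. So if a finitely generated group violates either conclusion of Corollary \ref{growth}, then one of its finite index subgroups acts without a global fixed point on an $\R$-tree or on a CAT(0) cube complex. Theorem \ref{main} does not say which paths can be inserted from the lower strata. In particular, we do not know whether a Kazhdan group can have infinitely many pairwise non-conjugate homomorphisms to $\Out(F_n)$ whose images have no finite orbit on non-trivial conjugacy classes of $F_n$.

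\medskip

It remains to construct the group in Theorem \ref{example}. Recall that $\SAut(F_m)$ is generated by the Nielsen transvections $x_i\mapsto x_ix_j^{\pm1}$ and $x_i\mapsto x_j^{\pm1}x_i$.

\begin{theorem}[Kaluba, Kielak, Nowak \cite{KKN}]\label{kkn}
There is $c>0$ such that, for all $m\ge7$, the Kazhdan constant $\kappa_m$ of $\SAut(F_m)$ with respect to the Nielsen transvections satisfies $\kappa_m^2\ge c/m$.
\end{theorem}

So we can fix an even number $q\ge4$ such that $m=3q$ and $M=\binom{q}{q/2}$ satisfy $\kappa_m^2M\ge64$. Let $n\ge m+2$, and let $x_1,\dots,x_m,a,b,\dots$ be a basis of $F_n$. Let $K=\SAut(F_m)$ act on $\langle x_1,\dots,x_m\rangle$ and fix the other letters. For $J\subset\{1,\dots,m\}$ let $t_J$ be the automorphism that sends $x_j$ to $x_ja$ for $j\in J$ and fixes the other letters. The $t_J$ commute with each other. Put $t=t_{\{1\}}$ and
$$\Lambda_N=\langle K,t^N\rangle\le\Aut(F_n)\quad(N\ge1),\qquad\Lambda=\Lambda_1 .$$
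The isomorphism type of $\Lambda$ does not depend on $n$.

\begin{lemma}\label{copies}
Every $\Lambda_N$ is isomorphic to $\Lambda$ and embeds in $\Out(F_n)$. The images for different $N$ are not conjugate.
\end{lemma}

\begin{proof}
Let $\iota$ be the injective endomorphism of $F_n$ that sends $a$ to $a^N$ and fixes the other letters. It commutes with $K$, and $\iota t=t^N\iota$. So restriction to $\iota(F_n)$ gives an epimorphism $\Lambda_N\to\Lambda$. It is injective because every element of $\Lambda_N$ fixes $a$. The group $\Lambda_N$ embeds in $\Out(F_n)$ because an inner automorphism fixing $a$ and $b$ is trivial. Finally, the group of coinvariants of $\Lambda_N$ on $H_1(F_n;\Z)$ is $\Z/N\oplus\Z^{n-m-1}$, and this is an invariant of the conjugacy class of the image.
\end{proof}

The proof of the last lemma ends with an inequality $Q^2\ge Q$, in the spirit of Ozawa's criterion \cite{Oz}.

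\begin{lemma}\label{kazhdan}
The group $\Lambda$ has property {\rm(T)}.
\end{lemma}

\begin{proof}
Let $j_0\in J$. After replacing $x_j$ by $x_jx_{j_0}^{-1}$ for the other $j\in J$, the automorphism $t_J$ moves only the basis element $x_{j_0}$. The same can be done for two disjoint sets at once. The determinant of the change of basis can be corrected by inverting a basis element of $F_m$ that is not moved. Therefore:
\begin{itemize}
\item[(a)] if $J\ne\emptyset$, then $t_J$ is $K$-conjugate to $t$;
\item[(b)] if neither of $J,J'$ contains the other, then $t_J^{-1}t_{J'}=t_{J\setminus J'}^{-1}t_{J'\setminus J}$ is $K$-conjugate to $t_{\{1\}}^{-1}t_{\{2\}}$.
\end{itemize}

Consider a unitary representation of $\Lambda$ on $\mathcal H$, and let $P$ be the orthogonal projection onto the space $\mathcal H^K$ of $K$-invariant vectors. Fix $v\in\mathcal H^K$, and put $z(g)=gv-v$ and $\beta=\|z(t)\|$. We have $z(kgk^{-1})=kz(g)$ for $k\in K$, and $\|z(g)-z(g')\|=\|z(g^{-1}g')\|$.

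By (a) and (b), the vectors $z(t_J)$ with $|J|=q/2$ are the vertices of a regular simplex of side at most $2\beta$. Divide $\{1,\dots,m\}$ into sets $I_1,I_2,I_3$ of size $q$. Let $u_l$ be the barycenter of the $M$ vertices with $J\subset I_l$. In a regular simplex of side $\ell$, the barycenters of two disjoint faces with $M$ vertices each are at distance $\ell/\sqrt M$. So $\|u_1-u_l\|\le2\beta/\sqrt M$.

A Nielsen transvection $k$ involves only two indices. Hence, for some $l$, it commutes with every $t_J$ with $J\subset I_l$, and so it fixes $u_l$. It follows that $\|ku_1-u_1\|\le4\beta/\sqrt M$ for all Nielsen transvections $k$. Writing $u=u_1$ and using (a), we get
$$\|u-Pu\|\le\frac{4\beta}{\kappa_m\sqrt M}\le\frac\beta2,\qquad Pu=Pz(t).$$
Let $u'$ be the barycenter of the vectors $z(t_J^{-1})$ with $J\subset I_2$ and $|J|=q/2$. The same argument gives $\|u'-Pu'\|\le\beta/2$ and $Pu'=Pz(t^{-1})$.

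If $J,J'$ are disjoint and non-empty, then $\|z(t_J)-z(t_{J'}^{-1})\|=\|z(t_{J\cup J'})\|=\beta$. Both vectors have norm $\beta$, so $\mathrm{Re}\langle z(t_J),z(t_{J'}^{-1})\rangle=\beta^2/2$. Averaging gives $\mathrm{Re}\langle u,u'\rangle=\beta^2/2$, whence
$$\mathrm{Re}\langle Pz(t),Pz(t^{-1})\rangle=\mathrm{Re}\langle u,u'\rangle-\mathrm{Re}\langle u-Pu,u'-Pu'\rangle\ge\beta^2/4 .$$

Let $Q$ be the positive operator $P(2-t-t^{-1})$ on $\mathcal H^K$. Then
$$\|Qv\|^2=\|Pz(t)+Pz(t^{-1})\|^2\ge4\,\mathrm{Re}\langle Pz(t),Pz(t^{-1})\rangle\ge\beta^2=\langle Qv,v\rangle .$$
Thus $Q^2\ge Q$, and the spectrum of $Q$ misses the interval $(0,1)$. The kernel of $Q$ consists of the $\Lambda$-invariant vectors. If it is zero, then $Q\ge1$, that is, $\|tv-v\|\ge\|v\|$ for all $v\in\mathcal H^K$. Since $K$ has property (T), almost invariant unit vectors would be close to $\mathcal H^K$. So in this case there are none.
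\end{proof}

Lemmas \ref{copies} and \ref{kazhdan} together prove Theorem \ref{example}.

\end{document}
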